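\documentclass[letterpaper,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\Pstar}{\mathcal P_*}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

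\begin{document}

\title[Ascent with Noisy Restarts]{Ascent with Noisy Restarts: Exact Ground States of the Sherrington--Kirkpatrick Model in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that finds an exact ground state of the Sherrington--Kirkpatrick model on $n$ spins, with high probability, in time $\exp(O(n^{4/5}\log^6 n))$ and polynomial space. The algorithm repeatedly runs an approximate optimizer on noisy copies of the instance. The analysis treats this optimizer as a black box, and rests on a count of approximately stable configurations and a transport inequality.

For the optimizer we use an ascent in the solid cube whose steps are prescribed by a linear program. It reaches a $(1-\varepsilon)$ fraction of the optimum for every $\varepsilon\ge Cn^{-1/2}$, in time $O(n^2/\varepsilon)+\varepsilon^{-O(1)}$, with no oracle for the Parisi solution. It uses $O(1/\varepsilon)$ matrix--vector products, and we prove that every algorithm needs $\Omega(1/\varepsilon)$ of them when $\varepsilon\ge C(\log n/n)^{1/3}$.
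\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Jekel, Sandhu and Shi \cite{JSS} carried Subag's Hessian ascent \cite{Subag} from the sphere to the hypercube. Their main theorem finds a $(1-\varepsilon)$-approximate ground state of the Sherrington--Kirkpatrick (SK) model in time nearly quadratic in $n$ and exponential in $1/\varepsilon^2$. It requires $\varepsilon\gtrsim(\log n)^{-1/2}$, full replica symmetry breaking (fRSB), and oracles for the Parisi measure and the solution of the Parisi PDE. Since then fRSB has been proved \cite{Lopatto,HBChen,OAIsupport}. Herman, Chakrabarti, Kim and Ozgul \cite{HCKO}, also using oracles, have reached time $O(n^2/\varepsilon)$ for $\varepsilon\gtrsim n^{-1/2}\log n$. Below that accuracy, the rigorous running times that we know of are exponential in $n$.

We treat the whole range of accuracies, including $\varepsilon=0$. The main result is that the \emph{exact} ground state can be found in time $\exp(n^{4/5+o(1)})$. In the polynomial-time range we remove the oracles, and we show that order $1/\varepsilon$ is the optimal number of matrix--vector products for all $\varepsilon$ down to $n^{-1/3+o(1)}$.

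\subsection{Background}

\subsubsection{The Sherrington--Kirkpatrick model}

Let $A$ be an $n\times n$ GOE matrix. It is symmetric, with independent centered Gaussian entries of variance $1/n$ above the diagonal and $2/n$ on it. Put
\[
H(\sigma)=\tfrac12\ip{\sigma,A\sigma},\qquad \OPT=\max_{\sigma\in\{\pm1\}^n}H(\sigma).
\]
The Hamiltonian of \cite{JSS} is $\sqrt2H$. Each $H(\sigma)$ has variance $n/2$, so Gaussian concentration gives, for either choice of sign,
\begin{equation}\label{eq:conc}
\Pr\big(\pm(\OPT-\E\,\OPT)\ge u\big)\le e^{-u^2/n}\qquad(u\ge0).
\end{equation}

\subsubsection{The Parisi formula at zero temperature}

For a nondecreasing, right-continuous, integrable function $\gamma:[0,1)\to[0,\infty)$, let $\Phi$ solve
\begin{equation}\label{eq:pde}
\partial_t\Phi+\tfrac12\big(\partial_{xx}\Phi+\gamma(t)(\partial_x\Phi)^2\big)=0,\qquad\Phi(1,x)=|x|.
\end{equation}
Auffinger and Chen \cite{AC} proved that $\E\,\OPT/n$ converges to
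\[
\Pstar=\min_\gamma\Big[\Phi(0,0)-\frac12\int_0^1t\gamma(t)\,dt\Big]>0 .
\]
From now on $\gamma$ is the minimizer and $\Phi$ is the corresponding solution. The next theorem collects everything that we import from spin glass theory.

\begin{theorem}[Known properties of the minimizer]\label{thm:known}\leavevmode
\begin{enumerate}
\item \textbf{Guerra's bound} \cite{Guerra,AC}\textbf{:} $\E\,\OPT\le n\Pstar$ for every $n$.
\item \textbf{Full support} \cite[Theorem 1.3]{HBChen}\textbf{:} $\gamma$ is continuous and strictly increasing on $[0,1)$.
\item \textbf{Regularity} \cite{CHL,AMS}\textbf{:} $\Phi$ is continuous on $[0,1]\times\R$, and convex and $1$-Lipschitz in $x$. By (2), it is $C^{1,2}$ on $[0,1)\times\R$.
\item \textbf{Stationarity} \cite[Proposition 3]{CHL}, \cite[Lemma 6.15]{AMS}\textbf{:} Let $B$ be a Brownian motion, and let $dX_t=\gamma(t)\partial_x\Phi(t,X_t)\,dt+dB_t$ with $X_0=0$. Then $M_t=\partial_x\Phi(t,X_t)$ is a martingale and, by (2), $\E M_t^2=t$ for all $t\in[0,1)$.
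\end{enumerate}
\end{theorem}

Part (2) is the zero-temperature form of fRSB. It comes from a recent preprint, and full support is also proved in \cite{OAIsupport}. Theorem \ref{thm:reduction} below does not use any part of Theorem \ref{thm:known}.

\subsubsection{Algorithms to find the maximizers}

Under fRSB, Montanari \cite{Montanari} obtained the first $(1-\varepsilon)$-approximation by incremental message passing. El Alaoui, Montanari and Sellke \cite{AMS} described the reach of that method by a control problem for bounded martingales. The algorithm of \cite{JSS} is spectral. That of \cite{HCKO} replaces the Onsager correction with a construction of Reeves \cite{Reeves}, which makes the corrected products exactly Gaussian. It fails with probability at most $\alpha$ when $n\ge C\varepsilon^{-2}\log^2(e/\varepsilon)\log(C/\alpha)$. The operation counts in \cite{JSS,HCKO} exclude the computation of $\gamma$ and $\Phi$.

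For the exact problem, Montanaro \cite{Montanaro} analyzed branch-and-bound and obtained time $O(2^{0.451n})$, or $O(2^{0.226n})$ on a quantum computer, for most instances. Gamarnik and K{\i}z{\i}lda\u{g} \cite{GK} proved that computing the partition function exactly is hard on average, and raised the corresponding question for the ground state. At fixed low temperature, Glauber dynamics is shown in \cite{OAImixing} to mix in subexponential time from a typical \emph{equilibrium} configuration. That statement presupposes such a configuration and does not give an optimization algorithm.

\subsection{Main Results}

\subsubsection{Concept: noisy restarts}

The Gaussian law is invariant under the gauge transformations $A_{ij}\mapsto\xi_i\xi_jA_{ij}$ with $\xi\in\{\pm1\}^n$. We may therefore fix the configuration $\one=(1,\dots,1)$ and compare two laws for the matrix. Under the first, $\one$ is the ground state. Under the second, $\one$ is the output of a given approximate optimizer, after some local polishing.

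Both laws live on one convex set, and we show that this set is not much larger than either of them. Convexity then forces the two laws to be close in Wasserstein distance. A little Gaussian noise can bridge that distance with subexponentially small probability. Thus, with such a probability, the optimizer run on a noisy copy of $A$ lands near the ground state of $A$ itself.

\subsubsection{Main results on the algorithms}

We charge unit cost for real arithmetic, comparisons, square roots, Gaussian samples and evaluations of the Gaussian distribution function. There is no oracle for $\gamma$ or $\Phi$. Probabilities are over $A$ and the randomness of the algorithm. Throughout, $n$ exceeds an absolute constant.

\begin{theorem}[Exact ground states in subexponential time]\label{thm:exact}
There is a randomized algorithm that runs in time $\exp(Cn^{4/5}\log^6n)$ and polynomial space and, with probability at least $1-\exp(-n^{3/5})$, outputs $\sigma\in\{\pm1\}^n$ with
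\[
H(\sigma)=\OPT .
\]
On the same event, it visits every configuration of energy at least $\OPT-n^{1/10}$.
\end{theorem}

This follows from the next two theorems.

\begin{theorem}[Exact optimization reduces to approximate optimization]\label{thm:reduction}
Let $n^{-1/2}\le\varepsilon\le1/32$ and $\delta=\varepsilon^{2/5}$. Let $\cA$ be any randomized algorithm whose output $\sigma\in\{\pm1\}^n$ satisfies $H(\sigma)\ge\OPT-\varepsilon n$ with probability at least $1/2$. Run Algorithm \ref{alg:restart} with $\lceil\exp(Cn\delta\log^6n)\rceil$ calls to $\cA$. With probability at least $1-\exp(-n\delta^2)$, it visits every configuration of energy at least $\OPT-\delta^2\sqrt n$, and in particular it returns a ground state.
\end{theorem}

\begin{theorem}[Ascent without oracles]\label{thm:ascent}
Let $2\le K\le\sqrt n$ be an integer. After $K^{O(1)}$ preprocessing that depends only on $K$, Algorithm \ref{alg:ascent} uses $K-1$ products with $A$ and $O(Kn^2)$ operations. Its output $\sigma\in\{\pm1\}^n$ satisfies
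\[
\Pr\big(H(\sigma)\ge\OPT-Cn/K\big)\ge1-2e^{-n/K^2}.
\]
For $Cn^{-1/2}\le\varepsilon\le1$, it thus achieves $H(\sigma)\ge(1-\varepsilon)\OPT$ with probability at least $1-2e^{-c\varepsilon^2n}$, in total time $O(n^2/\varepsilon)+\varepsilon^{-O(1)}$.
\end{theorem}

The number of products in Theorem \ref{thm:ascent} is optimal up to a constant factor, in the following range.

\begin{theorem}[Lower bound for matrix--vector algorithms]\label{thm:lower}
Let $K\ge1$ and $K^3\log n\le cn$. Consider any randomized algorithm, with unlimited computing power, that sees $A$ only through $K$ adaptively chosen products $v\mapsto Av$. With probability at least $1-Ce^{-cn/K^2}$, its output $\sigma\in\{\pm1\}^n$ satisfies $H(\sigma)\le(1-c/K)\OPT$.
\end{theorem}

\subsubsection{Ingredients in the analysis}

\begin{enumerate}
\item \textbf{A linear program for the Parisi martingale} (\S\ref{sec:lp}). We discretize the control problem of \cite{AMS} and optimize over occupation measures, a standard device for Markov decision problems \cite{Manne}. The Parisi solution serves only to show that the optimum is large.
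\item \textbf{An energy estimate for arbitrary bounded martingales} (\S\ref{sec:energy}). We run the resulting martingale on the matrix using the Gaussian queries of \cite{Reeves,HCKO}. The idea of applying these queries to the SK model, and the rate $O(1/K)$, are due to \cite{HCKO}. Our estimate needs no smoothness, so it applies to whatever the linear program returns.
\item \textbf{Verification along an arbitrary algorithm} (\S\ref{sec:lower}). We apply It\^o's formula to $\Phi$, as in \cite{AMS}, but in $\R^n$ and along any sequence of queries. Each query is chosen before its answer is seen, and this delay costs order $n/K$ in total.
\item \textbf{Counting stable configurations} (\S\ref{sec:count}). We prove, up to a logarithm, the linear pseudogap bound for local fields predicted in physics \cite{PP,MW}. A change of variables that raises the small fields then bounds the number of stable configurations.
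\item \textbf{Transport} (\S\ref{sec:restart}). Ekeland's principle \cite{Ekeland} and Talagrand's inequality \cite{Talagrand} complete the reduction. Gauge symmetry and log-concavity of the disorder given a spin configuration were used by Aronow and Lopatto \cite{AL} for variance bounds.
\end{enumerate}

\subsubsection{Significance}

Theorem \ref{thm:exact} shows that exact optimization of the SK Hamiltonian is not exponentially hard on average. Theorem \ref{thm:reduction} says more: any polynomial rate of approximation already forces this. Theorem \ref{thm:ascent} is a smaller advance over \cite{HCKO}, since it only removes the oracles and a logarithm. Theorem \ref{thm:lower} shows that the $O(1/\varepsilon)$ products used there and here cannot be reduced to the $O(\varepsilon^{-1/2})$ that the Lanczos method uses on the sphere.

\subsection{Notation}

We write $|v|$ for the Euclidean norm, $|v|_1$ for the $\ell^1$ norm and $\norm{M}$ for the operator norm. The indicator vector of $S\subseteq[n]$ is $\one_S$, and $u_+=\max(u,0)$. Given orthonormal vectors $e_1,e_2,\dots$, the projection onto the span of the first $k$ is $P_k$, and $P_k^\perp=I-P_k$. The letters $c,C$ denote positive absolute constants that may change from line to line. Numbered constants stay fixed. Standard tools are collected in Appendix \ref{app:tools}.

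\section{The Parisi Martingale \& a Linear Program}\label{sec:lp}

Fix $K\ge2$ and put $\eta=1/K$. In this section we compute the one-dimensional process that each coordinate of the ascent will follow.

\begin{definition}[Scheme]
A \emph{scheme} consists of a martingale $(Y_k)_{k=0}^K$ and standard Gaussians $(g_k)_{k=1}^K$ adapted to the same filtration, with $g_k$ independent of the past at time $k-1$. Writing $\Delta_k=Y_k-Y_{k-1}$, we require
\[
Y_0=0,\qquad Y_K\in\{\pm1\},\qquad|\E\Delta_k^2-\eta|\le\eta^2\quad(1\le k\le K).
\]
Its \emph{value} is $V=\sqrt\eta\sum_{k=1}^K\E[\Delta_kg_k]$. It is \emph{Markov} if, given the past and $g_k$, the variable $Y_k$ is drawn from a kernel $Q_k(\,\cdot\mid Y_{k-1},g_k)$.
\end{definition}

Let $\omega=1/(144K^5)$ and $\Gamma=\omega\mathbb Z\cap[-1,1]$.

\begin{lemma}[A good scheme on a grid]\label{lem:grid}
There is a $\Gamma$-valued scheme with $V\ge\Pstar-\eta$.
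\end{lemma}

\begin{proof}
Take $B,X,M$ from Theorem \ref{thm:known}. The limit $M_1=\lim_{t\to1}M_t$ has $|M_1|\le1$ and $\E M_1^2=1$, so $M_1\in\{\pm1\}$. Convexity gives $M_tX_t\ge\Phi(t,X_t)-\Phi(t,0)$, and letting $t\to1$ yields $M_1X_1=|X_1|$. By It\^o's formula and the martingale property,
\[
\E|X_1|=\Phi(0,0)+\frac12\int_0^1t\gamma(t)\,dt,\qquad
\E[M_1X_1]=\E[M_1B_1]+\int_0^1t\gamma(t)\,dt .
\]
We recover the identity $\E[M_1B_1]=\Pstar$ of \cite{AMS}.

Put $g_k=\eta^{-1/2}(B_{k\eta}-B_{(k-1)\eta})$ and $D_k=M_{k\eta}-M_{(k-1)\eta}$. Then $\E D_k^2=\eta$ and $\sqrt\eta\sum_k\E[D_kg_k]=\Pstar$. Using fresh randomness, round each $(1-K\omega)D_k$ without bias to an adjacent point of $\omega\mathbb Z$. The partial sums $\tilde Y_k$ of the rounded increments form a martingale with $|\tilde Y_k|\le1$ and $|\tilde Y_k-M_{k\eta}|\le2K\omega$.

Let $Y_k=\tilde Y_k$ for $k<K$, and let $Y_K$ be a random sign with conditional mean $\tilde Y_K$. Then $\E(Y_K-\tilde Y_K)^2=\E(1-\tilde Y_K^2)\le4K\omega$. Hence, for every $k$,
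\[
\norm{\Delta_k-D_k}_{L^2}\le4K\omega+2\sqrt{K\omega}\le\eta^2/2 .
\]
Both $\Delta_k$ and $D_k$ have $L^2$ norm at most $1$. Therefore $|\E\Delta_k^2-\eta|\le\eta^2$ and $|V-\Pstar|\le\eta$.
\end{proof}

\begin{proposition}[Computing a scheme]\label{prop:lp}
A $\Gamma$-valued Markov scheme with $V\ge\Pstar-3\eta$ can be computed in time $K^{O(1)}$. Each of its transitions can then be sampled in time $O(\log K)$.
\end{proposition}

\begin{proof}
Partition $\R$ into $L$ intervals of equal Gaussian measure, and let $b(g)$ be the interval containing $g$. All finite endpoints have absolute value at most $\sqrt{2\log L}$. So replacing a standard Gaussian $g$ by a finite endpoint of $b(g)$ has mean square error $O(L^{-1}\log L)$. With $L=O(K^3)$ we can thus compute rationals $z_b$, of $O(\log K)$ bits each, such that $\norm{g-z_{b(g)}}_{L^2}\le\eta$. Every scheme has $\sum_k\norm{\Delta_k}_{L^2}\le\sqrt K$. Consequently, replacing $g_k$ by $z_{b(g_k)}$ in the definition of $V$ changes it by at most $\eta$.

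Introduce variables $\pi_k(y,b,y')\ge0$ for $k\in[K]$, $b\in[L]$ and $y,y'\in\Gamma$. Let $\rho_0$ be the point mass at $0$, and put $\rho_k(y')=\sum_{y,b}\pi_k(y,b,y')$. Maximize $\sum_{k,y,b,y'}\pi_k(y,b,y')(y'-y)z_b$ subject to the constraints
\begin{gather*}
\sum_{y'}\pi_k(y,b,y')=\frac{\rho_{k-1}(y)}L,\qquad
\sum_{b,y'}\pi_k(y,b,y')(y'-y)=0,\\
\Big|\sum_{y,b,y'}\pi_k(y,b,y')(y'-y)^2-\eta\Big|\le\eta^2,\qquad
\rho_K(1)+\rho_K(-1)=1,
\end{gather*}
for all values of the free indices. This rational linear program has size $K^{O(1)}$, so it can be solved in time $K^{O(1)}$.

For any $\Gamma$-valued scheme, the laws of the triples $(Y_{k-1},b(g_k),Y_k)$ form a feasible point. Conversely, given a feasible point, set $Q_k(y'\mid y,g)=L\pi_k(y,b(g),y')/\rho_{k-1}(y)$ whenever $\rho_{k-1}(y)>0$. By induction on $k$, the resulting chain has triples with laws $\pi_k$, so it is a Markov scheme. For an optimal point, comparison with Lemma \ref{lem:grid} gives $V\ge\Pstar-3\eta$. Transitions are sampled by binary search in a table.
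\end{proof}

\section{Energy Analysis of the Ascent}\label{sec:energy}

\subsection{The algorithm and its law}

\begin{algorithm}[ht]
\caption{Martingale ascent}\label{alg:ascent}
\begin{algorithmic}[1]
\State Compute the kernels $Q_1,\dots,Q_K$ of Proposition \ref{prop:lp}.
\State Set $m_0\gets0$ and sample $g_1\sim\mathcal N(0,I_n)$.
\For{$k=1,\dots,K$}
\State Sample $m_{k,i}\sim Q_k(\,\cdot\mid m_{k-1,i},g_{k,i})$ independently for $i\in[n]$, and set $\Delta_k\gets m_k-m_{k-1}$.
\State $e_k\gets P_{k-1}^\perp\Delta_k/|P_{k-1}^\perp\Delta_k|$.
\State If $k<K$, sample $z_k\sim\mathcal N(0,I_n)$ and set $g_{k+1}\gets\sqrt n\,P_k^\perp Ae_k+P_kz_k$.
\EndFor
\State \textbf{return} $\sigma=m_K$.
\end{algorithmic}
\end{algorithm}

If $P_{k-1}^\perp\Delta_k=0$, a fixed rule chooses a unit vector $e_k$ orthogonal to the earlier ones. Each iteration costs $O(n^2)$ operations. In this section $g_k$ and $\Delta_k$ are vectors.

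Put $\zeta_k=\sqrt{n/2}\,\ip{e_k,Ae_k}$. By Lemma \ref{lem:cond}, given the history up to the choice of $e_k$, the pair $(g_{k+1},\zeta_k)$ is a standard Gaussian vector. The same holds for $\zeta_K$. This has two consequences.
\begin{itemize}
\item The $n$ sequences $(m_{k,i},g_{k,i})_{k\le K}$ are independent copies of the scheme.
\item The variables $\zeta_1,\dots,\zeta_K$ are independent standard Gaussians, independent of these sequences.
\end{itemize}
Let $\cF_k$ be generated by $(m_j,g_j)_{j\le k}$, so that $e_k$ is $\cF_k$-measurable. Set
\[
p=n/K^2\ge1,\qquad s=\sqrt{n\eta},\qquad\text{so that}\qquad Kp=\sqrt{np}=n/K .
\]

\begin{proposition}[Energy of the output]\label{prop:energy}
Let $2\le K\le\sqrt n$. For any Markov scheme of value $V$, the output satisfies $\norm{H(\sigma)-nV}_{L^p}\le Cn/K$.
\end{proposition}

\subsection{Expansion of the energy}

Define
\[
w_k=\sigma-m_k,\qquad r_k=\Delta_k-se_k,\qquad a_k=\ip{\sigma,e_k},
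\]
and, for $k<K$,
\[
b_k=\ip{P_k^\perp\sigma,Ae_k}=n^{-1/2}\ip{w_k-P_kw_k,g_{k+1}},\qquad
\chi_k=\eta^{-1/2}\,\E[\Delta_{k+1,1}\,g_{k+1,1}].
\]
The second expression for $b_k$ uses $P_km_k=m_k$. Note that $|\chi_k|\le2$. Since $\sigma=\sum_ka_ke_k$,
\[
H(\sigma)=\sum_{k<K}a_kb_k+R_0,\qquad R_0=(2n)^{-1/2}\sum_{k\le K}a_k^2\zeta_k .
\]
We expand each product around $(s,s\chi_k)$:
\[
a_kb_k=sb_k+\chi_ks(a_k-s)+(a_k-s)(b_k-s\chi_k).
\]
Since $m_{k-1}\perp e_k$, we have $a_k-s=\ip{w_k+r_k,e_k}$. Also $|\Delta_k|^2=s^2+2s\ip{r_k,e_k}+|r_k|^2$. Together these give
\[
s(a_k-s)=\ip{w_k,\Delta_k}+\tfrac12(|\Delta_k|^2-n\eta)-\ip{w_k,r_k}-\tfrac12|r_k|^2 .
\]
We arrive at the exact identity
\begin{equation}\label{eq:expansion}
H(\sigma)=\sum_{i=1}^nW_i+R_0-R_1-R_2+R_3,
\end{equation}
where
\begin{gather*}
W_i=\sum_{k<K}\Big[\sqrt\eta\,w_{k,i}g_{k+1,i}+\chi_kw_{k,i}\Delta_{k,i}+\tfrac12\chi_k(\Delta_{k,i}^2-\eta)\Big],\qquad
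R_1=\sqrt\eta\sum_{k<K}\ip{P_kw_k,g_{k+1}},\\
R_2=\sum_{k<K}\chi_k\big(\ip{w_k,r_k}+\tfrac12|r_k|^2\big),\qquad
R_3=\sum_{k<K}(a_k-s)(b_k-s\chi_k).
\end{gather*}

\subsection{The main term}

\begin{lemma}\label{lem:main}
We have $\norm{\sum_iW_i-nV}_{L^p}\le Cn/K$.
\end{lemma}

\begin{proof}
The $W_i$ are independent and identically distributed. By the martingale property,
\[
\E W_i=\sqrt\eta\sum_{k=2}^K\E[\Delta_{k,i}g_{k,i}]+\frac12\sum_{k<K}\chi_k(\E\Delta_{k,i}^2-\eta),
\]
so $|\E W_i-V|\le3\eta$. Dropping the index $i$ and summing over $k<K$, we have
\begin{align*}
\sqrt\eta\sum w_kg_{k+1}&=\sigma\sqrt\eta\sum g_{k+1}-\sqrt\eta\sum m_kg_{k+1},\\
\sum\chi_kw_k\Delta_k&=\sigma\sum\chi_k\Delta_k-\sum\chi_km_{k-1}\Delta_k-\sum\chi_k\Delta_k^2 .
\end{align*}
The terms on the first line are subgaussian, because $|m_k|\le1$. Those on the second line, and $\sum\Delta_k^2$, have exponential tails by Lemma \ref{lem:mart}. All constants are absolute. Bernstein's inequality now gives $\norm{\sum_i(W_i-\E W_i)}_{L^p}\le C(\sqrt{np}+p)\le Cn/K$.
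\end{proof}

\subsection{The remainder terms}

Let $j\le k$. Given $\cF_j$, the coordinates of $m_k-m_j$ are independent, centered and bounded by $2$. So for every $\cF_j$-measurable $v$ with $|v|\le1$, Hoeffding's inequality gives
\begin{equation}\label{eq:hoeff}
\norm{\ip{m_k-m_j,v}}_{L^q}\le C\sqrt q\qquad(q\ge1).
\end{equation}

\begin{lemma}[The increments are nearly orthogonal]\label{lem:r}
We have $\norm{\sum_k|r_k|^2}_{L^p}\le CKp$.
\end{lemma}

\begin{proof}
Since $r_k=P_{k-1}\Delta_k+(|P_{k-1}^\perp\Delta_k|-s)e_k$, we have $|r_k|\le2|P_{k-1}\Delta_k|+\big||\Delta_k|-s\big|$.

The variables $\Delta_{k,i}^2$ lie in $[0,4]$, have variance at most $8\eta$, and have mean within $\eta^2$ of $\eta$. Bernstein's inequality and $n\eta^2=p\le s^2$ give $\norm{|\Delta_k|^2-s^2}_{L^{2p}}\le Cs\sqrt p$. Hence $\norm{|\Delta_k|-s}_{L^{2p}}\le C\sqrt p$, and these terms contribute at most $CKp$.

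For the projections, write
\[
\sum_k|P_{k-1}\Delta_k|^2=\sum_{j<K}\Big|\sum_{i=1}^ne_{j,i}v_{j,i}\Big|^2,\qquad v_{j,i}=(\Delta_{k,i})_{k>j}\in\R^{K-j}.
\]
Given $\cF_j$, the vectors $v_{j,1},\dots,v_{j,n}$ are independent and centered. Their lengths are subgaussian by Lemma \ref{lem:mart}. By Lemma \ref{lem:vector}, each term of the sum over $j$ has $L^p$ norm at most $Cp$.
\end{proof}

\begin{lemma}\label{lem:rem}
Each of $R_0,R_1,R_2,R_3$ has $L^p$ norm at most $Cn/K$.
\end{lemma}

\begin{proof}
\emph{The term $R_0$.} Given $\cF_K$, it is a centered Gaussian of variance $\sum_ka_k^4/(2n)\le n/2$. Its norm is therefore at most $C\sqrt{np}$.

\emph{The term $R_1$.} Expand $P_k=\sum_{j\le k}e_je_j^{\mathsf T}$ and fix $j$. For $k\ge j$ put $x_k=\ip{m_k-m_j,e_j}$ and $y_{k+1}=\sqrt\eta\,\ip{g_{k+1},e_j}$. The contribution of $j$ is
\[
x_K\sum_{k=j}^{K-1}y_{k+1}-\sum_{k=j}^{K-1}x_ky_{k+1}.
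\]
Given $\cF_k$, the variable $y_{k+1}$ is $\mathcal N(0,\eta)$. By \eqref{eq:hoeff} and H\"older's inequality, the first term has $L^p$ norm at most $Cp$. By \eqref{eq:hoeff} and \eqref{eq:bdg} with $q=2p$, so does the second. Summing over $j$ gives $CKp$.

\emph{The term $R_2$.} We have $|\ip{w_k,r_k}|\le|r_k|^2+\ip{w_k,r_k/|r_k|}^2$, with $0/0=0$. The vector $r_k$ is $\cF_k$-measurable, so \eqref{eq:hoeff} and Lemma \ref{lem:r} give the bound $CKp$.

\emph{The term $R_3$.} Since $a_k-s=\ip{w_k+r_k,e_k}$, the same two estimates give $\norm{\sum_k(a_k-s)^2}_{L^p}\le CKp$. Next,
\[
b_k-s\chi_k=\frac1{\sqrt n}\sum_{i=1}^n\big(w_{k,i}g_{k+1,i}-\E[w_{k,i}g_{k+1,i}]\big)-\frac1{\sqrt n}\sum_{j\le k}\ip{w_k,e_j}\ip{g_{k+1},e_j}.
\]
The first sum has independent subgaussian terms. Each product in the second has $L^{2p}$ norm at most $Cp$. Thus $\norm{b_k-s\chi_k}_{L^{2p}}\le C(\sqrt p+Kp/\sqrt n)=2C\sqrt p$. We conclude with $|R_3|\le\sum_k(a_k-s)^2+\sum_k(b_k-s\chi_k)^2$.
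\end{proof}

\subsection{Conclusion of the energy argument}

Proposition \ref{prop:energy} follows from \eqref{eq:expansion} and Lemmas \ref{lem:main} and \ref{lem:rem}.

\begin{proof}[Proof of Theorem \ref{thm:ascent}]
By Propositions \ref{prop:lp} and \ref{prop:energy} and Markov's inequality for the $p$th moment, $H(\sigma)\ge n\Pstar-Cn/K$ with probability at least $1-e^{-p}$. By Guerra's bound and \eqref{eq:conc}, $\OPT\le n\Pstar+n/K$ with probability at least $1-e^{-p}$. This proves the additive statement. Since $\Pstar>0$, the same two inequalities give the multiplicative statement when $K=\lceil C'/\varepsilon\rceil$ for a large absolute constant $C'$.
\end{proof}

Taking $K=\lfloor\sqrt n\rfloor$ in the two propositions also gives
\begin{equation}\label{eq:optlower}
\E\,\OPT\ge n\Pstar-C\sqrt n .
\end{equation}
A sharper bound is proved in \cite{AL}, but this one is enough for the next section.

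\section{Optimality of the Number of Matrix--Vector Products}\label{sec:lower}

Fix an algorithm that makes $K$ queries, and put $L=K+1$. By linearity we may assume that the queries $e_1,\dots,e_K$ are orthonormal. Add a last orthonormal query $e_L$ such that the output lies in the span of $e_1,\dots,e_L$. For a unit vector $a\in\R^L$ write $x(a)=\sqrt n\sum_ka_ke_k$. The output is $x(a^*)$ for a random unit vector $a^*$. We first treat a deterministic $a$.

\begin{lemma}[The cost of delay]\label{lem:delay}
Fix a unit vector $a$ with nonzero entries, and let $0<u\le n$. With probability at least $1-4e^{-u^2/(2n)}$, the following holds. If $\max_i|x(a)_i|\le1+n^{-3/2}$, then
\[
H(x(a))\le n\Pstar-\frac{\gamma(1/2)\,n}{16L}+2u+1 .
\]
\end{lemma}

\begin{proof}
Write $x=x(a)$, $y_k=\sqrt n\,P_k^\perp Ae_k$ and $t_k=\sum_{j\le k}a_j^2$. Then
\[
H(x)=\Big\langle x,\sum_ka_ky_k\Big\rangle+Z',\qquad Z'=\frac n2\sum_ka_k^2\ip{e_k,Ae_k}.
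\]
By Lemma \ref{lem:cond}, $Z'$ is a centered Gaussian of variance at most $n/2$. Moreover, given the history up to the choice of $e_k$, the vector $a_ky_k$ is $\mathcal N(0,(t_k-t_{k-1})P_k^\perp)$.

Interpolate the partial sums of the $a_ky_k$ with independent Brownian bridges, projected by $P_k^\perp$ on $[t_{k-1},t_k]$. This gives a continuous martingale $(N_t)_{0\le t\le1}$ with $N_0=0$ and $N_1=\sum_ka_ky_k$. In its filtration $e_k$ is known at time $t_{k-1}$, and its covariation on $[t_{k-1},t_k)$ is $P_k^\perp\,dt$.

For $t\in[t_{k-1},t_k)$ put $\bar t=t_k$ and $x_t=\sqrt n\sum_{j\le k}a_je_j$. The process $x_t$ is adapted, and $\ip{x,x_t}=|x_t|^2=n\bar t$. Define $X_t=N_t+\int_0^t\gamma(r)x_r\,dr\in\R^n$. Then
\begin{equation}\label{eq:lb1}
H(x)=\ip{x,X_1}-n\int_0^1\gamma(t)\,\bar t\,dt+Z'.
\end{equation}

Apply It\^o's formula to $\sum_i\Phi(t,X_{t,i})$, and let $v_t=(\partial_x\Phi(t,X_{t,i}))_{i\le n}$. The diagonal entries of $P_k^\perp$ are at most $1$, and $\partial_{xx}\Phi\ge0$. So by \eqref{eq:pde} the drift is at most
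\[
\gamma(t)\big(\ip{v_t,x_t}-\tfrac12|v_t|^2\big)\le\tfrac12\gamma(t)|x_t|^2=\tfrac n2\gamma(t)\,\bar t .
\]
Letting $t\to1$, we obtain
\begin{equation}\label{eq:lb2}
|X_1|_1\le n\Phi(0,0)+\frac n2\int_0^1\gamma(t)\,\bar t\,dt+Z,\qquad Z=\int_0^1\ip{v_t,dN_t}.
\end{equation}
The quadratic variation of $Z$ is at most $n$. Hence $|Z|\le u$ and $|Z'|\le u$ with the stated probability.

On this event $|X_1|_1\le Cn$, and the hypothesis on $x$ gives $\ip{x,X_1}\le|X_1|_1+1$. Combining \eqref{eq:lb1} and \eqref{eq:lb2},
\[
H(x)\le n\Pstar-\frac n2\int_0^1\gamma(t)(\bar t-t)\,dt+2u+1 .
\]
The points $t_k$ cut $[1/2,1]$ into at most $L$ intervals. By Cauchy--Schwarz, $\int_{1/2}^1(\bar t-t)\,dt\ge1/(8L)$. The claim follows because $\gamma$ is nonnegative and nondecreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By Theorem \ref{thm:known}(2), $\gamma(1/2)>0$. Put $u=\min(\gamma(1/2),1)\,n/(100L)$. Take an $n^{-2}$-net of the unit sphere of $\R^L$ consisting of at most $n^{3L}$ unit vectors with nonzero entries. If $K^3\log n\le cn$ with $c$ small, then the following all hold with probability at least $1-Ce^{-cn/K^2}$:
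\begin{itemize}
\item the conclusion of Lemma \ref{lem:delay}, at every point of the net;
\item $\norm A\le3$;
\item $\OPT\ge n\Pstar-u$, by \eqref{eq:conc} and \eqref{eq:optlower}.
\end{itemize}
Let $a$ be a point of the net nearest to $a^*$. Then $|x(a)-\sigma|\le n^{-3/2}$, so the lemma applies to $a$, and $|H(\sigma)-H(x(a))|\le1$. Therefore
\[
H(\sigma)\le n\Pstar-6u+2u+2\le\OPT-u .
\]
Since $\OPT\le3n/2$, this gives $H(\sigma)\le(1-c/K)\OPT$.
\end{proof}

\section{Counting Stable Configurations}\label{sec:count}

The diagonal of $A$ adds the same constant to the energy of every configuration, so in this section and the next we set it to zero. Write $A_{ij}=J_{ij}/\sqrt n$, where $J=(J_{ij})_{i<j}$ has the standard Gaussian law $\nu$ on $\R^{\binom n2}$. For $\xi\in\{\pm1\}^n$ let $J^\xi_{ij}=\xi_i\xi_jJ_{ij}$. The map $J\mapsto J^\xi$ preserves $\nu$, and $H_{J^\xi}(\xi\sigma)=H_J(\sigma)$, where $\xi\sigma$ is the coordinatewise product.

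\subsection{Stability and regularity}

\begin{definition}[Stable configuration]
For real $d>0$, a configuration $\sigma$ is \emph{$d$-stable} if
\[
H(\tau)\le H(\sigma)+\frac d{\sqrt n}|\tau-\sigma|\qquad\text{for all }\tau\in\{\pm1\}^n .
\]
\end{definition}

Let $h=A\one$ be the vector of local fields at $\one$. For $S\subseteq[n]$ put
\begin{equation}\label{eq:cut}
\cut_J(S)=\ip{\one_S,A\one_{S^c}}=\sum_{i\in S}h_i-\ip{\one_S,A\one_S}.
\end{equation}
Flipping the spins of $\one$ on $S$ lowers the energy by $2\cut_J(S)$. Thus $\one$ is $d$-stable if and only if
\begin{equation}\label{eq:stable}
\cut_J(S)\ge-d\sqrt{|S|/n}\qquad\text{for all }S\subseteq[n].
\end{equation}

Let $\kappa(m)=16\sqrt{m\log n/n}$, and let $A_U$ be the principal submatrix on $U$. Define
\[
\cR_d=\big\{J:\norm{A_U}\le\kappa(\max(|U|,d))\text{ for all }U\subseteq[n]\big\},\qquad
\cK_d=\{J\in\cR_d:\text{\eqref{eq:stable} holds}\}.
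\]
Both sets are closed and convex, and they increase with $d$. The set $\cR_d$ is gauge invariant. The goal of the section is the following bound. By gauge symmetry, it says that the expected number of $d$-stable configurations on the event $\cR_d$ is at most $\exp(C_0d\log^3n)$.

\begin{proposition}[Few stable configurations]\label{prop:count}
For every $d\ge\sqrt n$, we have $\nu(\cK_d)\le2^{-n}\exp(C_0d\log^3n)$.
\end{proposition}

We need one more event. Let $\cG$ be the set of $J$ with the following property. For all disjoint $U_1,U_2\subseteq[n]$ of equal size $N\ge10\sqrt n$, at least half of the $N^2$ couplings between $U_1$ and $U_2$ have $|J_{ij}|\ge1/2$.

\begin{lemma}[Regularity is typical]\label{lem:regular}
For $d\ge\sqrt n$ we have $\nu(\tfrac12\cR_d)\ge1-n^{-d}$. Also $\nu(\cG)\ge1-2^{-n}$.
\end{lemma}

\begin{proof}
For a unit vector $v$, the Gaussian $\ip{v,Av}$ has variance at most $2/n$. A $\frac14$-net of the sphere gives $\Pr(\norm{A_U}>x)\le2\cdot9^me^{-nx^2/16}$ when $|U|=m$. So the complement of $\frac12\cR_d$ has measure at most $\sum_{m=1}^n2(9n)^mn^{-4\max(m,d)}\le n^{-d}$.

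Since $\Pr(|J_{ij}|\ge1/2)>0.6$, Hoeffding's inequality shows that a given pair $U_1,U_2$ fails with probability at most $e^{-N^2/50}\le e^{-2n}$. There are at most $3^n$ pairs, and $3e^{-2}<1/2$.
\end{proof}

\subsection{The pseudogap}

If many spins have small local fields, then some subset of them can be flipped at a profit. The next lemma makes this classical argument \cite{PP,MW} quantitative.

\begin{lemma}[Few small fields]\label{lem:gap}
Let $d\ge\sqrt n$ and $J\in\cK_d\cap\cG$. Then for all $t\ge0$,
\[
\#\{i:h_i\le t\}\le C(nt^2+d)\log n .
\]
\end{lemma}

\begin{proof}
Choose disjoint $U_1,U_2\subseteq\{i:h_i\le t\}$ of the largest possible equal size $N$. We may assume $N\ge10d$. Put $\kappa=\kappa(2N)$, which bounds $\norm{A_{U_1\cup U_2}}$. Let $\alpha=c_0/\log n$, where $c_0$ is a small constant chosen below. For large $n$ we have $\alpha N\ge1$.

Keep $J$ fixed, and let $(\beta_i)$ be independent Bernoulli variables of mean $\alpha$. Define
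\[
S_1=\{i\in U_1:\beta_i=1\},\qquad U_+=\{j\in U_2:(A\one_{S_1})_j>0\},\qquad S=S_1\cup\{j\in U_+:\beta_j=1\}.
\]
Since $A$ has zero diagonal,
\[
\E\ip{\one_S,A\one_S}=\alpha^2\ip{\one_{U_1},A\one_{U_1}}+\alpha^2\,\E\ip{\one_{U_+},A\one_{U_+}}+2\alpha\sum_{j\in U_2}\E\big((A\one_{S_1})_j\big)_+ .
\]
Each of the first two terms is at least $-\alpha^2N\kappa$. For the third, write $(A\one_{S_1})_j=\alpha(A\one_{U_1})_j+F_j$, where $F_j=\sum_{i\in U_1}A_{ji}(\beta_i-\alpha)$ is centered. We have $\E(F_j)_+=\frac12\E|F_j|$ and $\sum_{j\in U_2}|(A\one_{U_1})_j|\le N\kappa$. Hence
\[
\E\ip{\one_S,A\one_S}\ge\alpha\sum_{j\in U_2}\E|F_j|-4\alpha^2N\kappa .
\]

Because $J\in\cG$, at least $N/4$ indices $j\in U_2$ have $|J_{ij}|\ge1/2$ for at least $N/4$ indices $i\in U_1$. Let $(\beta_i')$ be an independent copy of $(\beta_i)$. For each such $j$, symmetrization and Khintchine's inequality give
\[
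\E|F_j|\ge c\,\E\Big(\sum_{i\in U_1}A_{ji}^2(\beta_i-\beta_i')^2\Big)^{1/2}\ge c\sqrt{\alpha N/n}.
\]
The last step uses that a binomial variable whose mean is bounded below exceeds half its mean with probability bounded below. It follows that, for an absolute constant $c_1>0$,
\[
\E\ip{\one_S,A\one_S}\ge\big(c_1-64\sqrt{2c_0}\big)\frac{(\alpha N)^{3/2}}{\sqrt n}.
\]
Choose $c_0$ so that the bracket is at least $c_1/2$.

On the other hand, \eqref{eq:cut} and \eqref{eq:stable} give $\ip{\one_S,A\one_S}\le t|S|+d\sqrt{|S|/n}$, and $\E|S|\le2\alpha N$. Comparing the two bounds yields $\alpha N\le C(t\sqrt{\alpha Nn}+d)$. Therefore $\alpha N\le C(nt^2+d)$.
\end{proof}

\subsection{Conclusion of the counting argument}

\begin{proof}[Proof of Proposition \ref{prop:count}]
The claim is trivial for $d>n/2$, so assume $d\le n/2$. We construct a map that raises the small fields until a ground state lies close to $\one$, and that loses little Gaussian measure.

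Let $D$ be the linear map $J\mapsto h$. Then $(D^{\mathsf T}v)_{ij}=(v_i+v_j)/\sqrt n$, and $DD^{\mathsf T}=\frac{n-2}nI+\frac1n\one\one^{\mathsf T}$. This last matrix has norm at most $2$ and diagonal entries at most $1$. Put
\[
\lambda=\kappa(d),\qquad\theta(u)=\frac{\lambda^2}{4(\lambda+u_+)},\qquad\Psi(J)=J+D^{\mathsf T}\theta(DJ),
\]
where $\theta$ acts coordinatewise. Since $\theta$ is $\frac14$-Lipschitz, the map $\Psi-\mathrm{id}$ is $\frac12$-Lipschitz. So $\Psi$ is injective and bi-Lipschitz.

\emph{Step 1: the loss of measure.} Let $J\in\cK_d\cap\cG$. Away from a null set, the derivative of $\Psi$ is $I-D^{\mathsf T}\operatorname{diag}(|\theta'(h_i)|)D$. The subtracted matrix has spectrum in $[0,1/2]$, so
\[
-\log\det\nabla\Psi(J)\le2\sum_i|\theta'(h_i)|\le\sum_i\frac{\lambda^2}{(\lambda+(h_i)_+)^2}.
\]
Note that $d\le n\lambda^2$. By Lemma \ref{lem:gap}, the indices with $h_i\le\lambda$ contribute at most $Cn\lambda^2\log n$ to the last sum. The same is true for each range $2^l\lambda<h_i\le2^{l+1}\lambda$ with $l\ge0$, and $O(\log n)$ such ranges cover the remaining $h_i\le1$. The indices with $h_i>1$ contribute at most $n\lambda^2$. The sum is thus at most $Cn\lambda^2\log^2n\le Cd\log^3n$.

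For the Gaussian density we have
\[
\tfrac12\big(|\Psi(J)|^2-|J|^2\big)\le\sum_i\big(h_i\theta(h_i)+\theta(h_i)^2\big)\le n\lambda^2 .
\]
The change of variables formula now gives
\begin{equation}\label{eq:loss}
\nu(\cK_d\cap\cG)\le\exp(Cd\log^3n)\,\nu\big(\Psi(\cK_d\cap\cG)\big).
\end{equation}

\emph{Step 2: the image.} Let $J\in\cK_d$, and let $S$ have size $m$ with $d\le m\le n/2$. We claim that $\cut_{\Psi(J)}(S)>0$. Since $\theta>0$ and $|S^c|\ge n/2$,
\begin{equation}\label{eq:raise}
\cut_{\Psi(J)}(S)\ge\cut_J(S)+\frac12\sum_{i\in S}\theta(h_i).
\end{equation}
So we may assume $\cut_J(S)\le0$. Then \eqref{eq:cut} gives $\sum_{i\in S}h_i\le m\kappa(m)$. Applying \eqref{eq:cut} and \eqref{eq:stable} to $S_-=\{i\in S:h_i<0\}$ gives
\[
\sum_{i\in S_-}h_i\ge-d\sqrt{m/n}-m\kappa(m)\ge-2m\kappa(m).
\]
Hence the average of $(h_i)_+$ over $S$ is at most $3\kappa(m)$. The function $\theta$ is convex and decreasing on $[0,\infty)$, and $\lambda\le\kappa(m)$. By Jensen's inequality,
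\[
\sum_{i\in S}\theta(h_i)\ge\frac{m\lambda^2}{16\kappa(m)}=d\sqrt{\frac{m\log n}n}>2d\sqrt{\frac mn}.
\]
With \eqref{eq:stable} and \eqref{eq:raise}, this proves the claim.

Since $H$ is even, the claim shows that $H_{\Psi(J)}$ has a maximizer at Hamming distance less than $d$ from $\one$. Under $\nu$ there are almost surely exactly two maximizers. By gauge symmetry, each fixed configuration is a maximizer with probability $2^{1-n}$. Therefore $\nu(\Psi(\cK_d))\le2^{1-n}(n+1)^d$. Combine this with \eqref{eq:loss} and $\nu(\cG^c)\le2^{-n}$.
\end{proof}

\section{From Approximate to Exact Optimization}\label{sec:restart}

We regard $\cA$ as a randomized function of $J$. If it expects a GOE matrix, it is given an independent diagonal, which does not affect $\OPT-H(\sigma)$.

\begin{algorithm}[ht]
\caption{Noisy restarts}\label{alg:restart}
\begin{algorithmic}[1]
\For{each of the prescribed number of independent trials}
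\State Sample $Z\sim\nu$ and set $J'\gets(1-\delta)J+\sqrt{2\delta-\delta^2}\,Z$.
\State Sample $\xi$ uniformly from $\{\pm1\}^n$ and set $\sigma\gets\xi\,\cA\big((J')^\xi\big)$.
\State Flip each spin of $\sigma$ independently with probability $\delta$, and \emph{visit} the result.
\EndFor
\State \textbf{return} a visited configuration with the largest value of $H_J$.
\end{algorithmic}
\end{algorithm}

Throughout the section, $n^{-1/4}\le\delta\le1/4$ and $d=n\delta^2\ge\sqrt n$. Let
\[
Tf(J)=\E f\big(\sqrt{1-\delta}\,J+\sqrt\delta\,Z\big),\qquad Z\sim\nu .
\]
The operator $T$ is self-adjoint on $L^2(\nu)$ and commutes with gauge transformations. The noise in Algorithm \ref{alg:restart} corresponds to $T^2$. Write $\nu(f)=\int f\,d\nu$.

\begin{definition}
A measurable function $f$ is \emph{admissible} if $0\le f\le1$, $f$ vanishes outside $\cK_d\cap\frac12\cR_d$, and $\nu(f)\ge2^{-n}e^{-2d}$.
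\end{definition}

\subsection{Stability survives noise}

\begin{lemma}\label{lem:noise}
Let $d'=8(2C_0+1)\,n\delta\log^3n$. Every admissible $f$ satisfies $\int_{\cK_{d'}}Tf\,d\nu\ge\frac12\nu(f)$.
\end{lemma}

\begin{proof}
If $J$ and $Z$ both lie in $\frac12\cR_d$, then $\sqrt{1-\delta}\,J+\sqrt\delta\,Z\in\cR_d$. By self-adjointness and Lemma \ref{lem:regular},
\[
\int_{\cR_d^c}Tf\,d\nu\le n^{-d}\,\nu(f)\le\tfrac14\nu(f).
\]

Now let $u\ge d'$, so that $u\ge4d$, and let $J\in\cR_d\setminus\cK_u$. Since $\cR_d\subseteq\cR_u$, some set $S$ has $\cut_J(S)<-u\sqrt{|S|/n}$. For $\sqrt{1-\delta}\,J+\sqrt\delta\,Z$ to lie in $\cK_d$, we need
\[
\sqrt\delta\,\cut_Z(S)\ge\big(u\sqrt{1-\delta}-d\big)\sqrt{|S|/n}\ge\tfrac u2\sqrt{|S|/n}.
\]
The centered Gaussian $\cut_Z(S)$ has variance at most $|S|$. Hence $Tf(J)\le\exp(-u^2/(8n\delta))$.

Cover $\cR_d\setminus\cK_{d'}$ by the sets $\cR_d\cap(\cK_{2u}\setminus\cK_u)$ with $u=d',2d',4d',\dots$. By Proposition \ref{prop:count} and the choice of $d'$,
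\[
\int_{\cR_d\setminus\cK_{d'}}Tf\,d\nu\le2^{-n}\sum_u\exp\Big(2C_0u\log^3n-\frac{u^2}{8n\delta}\Big)\le2^{-n}\sum_ue^{-u}\le\tfrac14\nu(f).
\]
Since $\nu(Tf)=\nu(f)$, the lemma follows.
\end{proof}

\subsection{Transport between admissible functions}

\begin{proposition}[Noise connects admissible functions]\label{prop:connect}
There is an absolute constant $C_1$ such that, for all admissible $f_1$ and $f_2$,
\[
\int f_1\,T^2f_2\,d\nu\ge\nu(f_1)\exp(-C_1n\delta\log^6n).
\]
\end{proposition}

\begin{proof}
Let $\mu_j=f_j\nu/\nu(f_j)$, and let $\bar\nu$ be $\nu$ conditioned on the convex set $\cK_d$. The density of $\mu_j$ with respect to $\bar\nu$ is at most $\nu(\cK_d)/\nu(f_j)$. By Proposition \ref{prop:count},
\[
\KL(\mu_j\,\|\,\bar\nu)\le\ell:=C_0d\log^3n+2d .
\]
Lemma \ref{lem:transport}(1) and the triangle inequality give $W_2(\mu_1,\mu_2)^2\le8\ell$.

Put $\varphi_j=Tf_j/\nu(f_j)$. Then $\varphi_j\nu$ is the law of $\sqrt{1-\delta}\,J+\sqrt\delta\,Z$ when $J\sim\mu_j$. By Lemma \ref{lem:transport}(2), $\KL(\varphi_1\nu\,\|\,\varphi_2\nu)\le4\ell/\delta$. We now consider two events under the law $\varphi_1\nu$.

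First, the negative part of $\log(\varphi_1/\varphi_2)$ is at most $\varphi_2/\varphi_1$, which has mean $1$. So the positive part has mean at most $4\ell/\delta+1$. By Markov's inequality, $\varphi_2\ge\varphi_1e^{-32\ell/\delta-8}$ with probability at least $7/8$.

Second, $\cK_{d'}$ has probability at least $1/2$ by Lemma \ref{lem:noise}. Its subset on which $\varphi_1<1/(4\nu(\cK_{d'}))$ has probability at most $1/4$. So $\varphi_1\ge1/(4\nu(\cK_{d'}))$ with probability at least $1/4$.

Both events hold with probability at least $1/8$. Therefore
\[
\frac1{\nu(f_1)}\int f_1\,T^2f_2\,d\nu=\nu(f_2)\int\varphi_1\varphi_2\,d\nu\ge\frac{\nu(f_2)}{32\,\nu(\cK_{d'})}\,e^{-32\ell/\delta-8}.
\]
By Proposition \ref{prop:count}, $\nu(f_2)/\nu(\cK_{d'})\ge\exp(-2d-C_0d'\log^3n)$. Note that the factors $2^{-n}$ cancel here. Finally, $\ell/\delta\le Cn\delta\log^3n$ because $d=n\delta^2$.
\end{proof}

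\subsection{Conclusion of the restart argument}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Here $\delta=\varepsilon^{2/5}\in[n^{-1/5},1/4]$. For an input $J$, let $\sigma=\xi\cA(J^\xi)$ with $\xi$ uniform. Call the run \emph{successful} if $H_J(\sigma)\ge\max H_J-\varepsilon n$. For $J\sim\nu$, this has probability at least $1/2$.

\emph{Step 1: a stable point near the output.} For the analysis only, let $\hat\sigma$ be a uniformly chosen maximizer of $\tau\mapsto H_J(\tau)-d|\tau-\sigma|/\sqrt n$ on $\{\pm1\}^n$. By the triangle inequality, $\hat\sigma$ is $d$-stable. Comparing with $\tau=\sigma$ shows that $d|\hat\sigma-\sigma|/\sqrt n\le\varepsilon n$ on a successful run. The Hamming distance between $\hat\sigma$ and $\sigma$ is then
\begin{equation}\label{eq:hamming}
\tfrac14|\hat\sigma-\sigma|^2\le\frac{\varepsilon^2n^3}{4d^2}=\frac{n\delta}4 .
\end{equation}

For $J\in\frac12\cR_d$, let $p_\tau(J)$ be the probability that the run on $J$ is successful and $\hat\sigma=\tau$. For other $J$ put $p_\tau(J)=0$. The random gauge ensures that $p_\tau(J)=p_{\one}(J^\tau)$. All the $p_\tau$ therefore have the same integral, and
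\[
\nu(p_{\one})=2^{-n}\sum_\tau\nu(p_\tau)\ge2^{-n}\big(\tfrac12-n^{-d}\big).
\]
So $p_{\one}$ is admissible.

\emph{Step 2: every stable point is reached.} Let $\Lambda=C_1n\delta\log^6n$ and
\[
\mathcal B=\big\{J\in\cK_d\cap\tfrac12\cR_d:\ T^2p_{\one}(J)<e^{-\Lambda}\big\}.
\]
If the indicator of $\mathcal B$ were admissible, it would contradict Proposition \ref{prop:connect} with $f_2=p_{\one}$. Hence $\nu(\mathcal B)<2^{-n}e^{-2d}$. Take a union bound over the $2^n$ gauges. With probability at least $1-n^{-d}-e^{-2d}$, we have $J\in\frac12\cR_d$ and $J^\tau\notin\mathcal B$ for all $\tau$. For such $J$,
\[
T^2p_\tau(J)\ge e^{-\Lambda}\qquad\text{for every $d$-stable configuration $\tau$ of $H_J$.}
\]

\emph{Step 3: repetition.} Fix such $J$ and $\tau$. In one trial of Algorithm \ref{alg:restart}, with probability at least $T^2p_\tau(J)$, the run on $J'$ is successful and has $\hat\sigma=\tau$. By \eqref{eq:hamming}, the random flips then turn $\sigma$ into $\tau$ with probability at least $\delta^{n\delta/4}(1-\delta)^n$. So each trial visits $\tau$ with probability at least $q=\exp(-(C_1+1)n\delta\log^6n)$.

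After $\lceil2n/q\rceil$ trials, the probability of having missed some $d$-stable configuration is at most $2^ne^{-2n}\le e^{-n}$. The total failure probability is at most $n^{-d}+e^{-2d}+e^{-n}\le e^{-d}$. Distinct configurations are at distance at least $2$, so every configuration within $d/\sqrt n=\delta^2\sqrt n$ of $\OPT$ is $d$-stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $\cA$ be Algorithm \ref{alg:ascent} with $K=\lfloor\sqrt n/2\rfloor$. By Theorem \ref{thm:ascent}, it runs in polynomial time and satisfies the hypothesis of Theorem \ref{thm:reduction} with $\varepsilon=Cn^{-1/2}$ for some $C\ge1$. Then $n\delta=O(n^{4/5})$, $n\delta^2\ge n^{3/5}$ and $\delta^2\sqrt n\ge n^{1/10}$. Between trials, only the input, a counter and the best configuration so far need to be stored.
\end{proof}

\section{Discussion \& Open Problems}

\subsection{The exponent for exact optimization}

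We do not claim that $4/5$ is optimal, and we prove no lower bound on the running time of exact optimization. Up to logarithms, our exponent is the sum of three costs: $n\delta$ for the noise, $d/\delta$ for the transport, and $\varepsilon^2n^3/d^2$ for reaching a $d$-stable point. Suppose the output of the ascent were itself $n^{1/2+o(1)}$-stable with probability at least $1/2$. The third cost would then disappear, and the same proof would give the exponent $3/4$. We have not been able to prove this stability.

\subsection{Polynomial time at finer accuracy}

Theorem \ref{thm:lower} leaves open the optimal number of products for $n^{-1/2}\lesssim\varepsilon\lesssim(\log n/n)^{1/3}$. The restriction comes from the union bound over the net. Whether accuracy $o(n^{-1/2})$ is possible in polynomial time, a question raised in \cite{HCKO}, also remains open.

\subsection{Other disorder}

Section \ref{sec:restart} uses the Gaussian law twice: it is preserved by the noise, and it satisfies a transport inequality on convex sets. We do not know whether Theorem \ref{thm:exact} holds for $\pm1$ couplings.

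\appendix

\section{Probabilistic Tools}\label{app:tools}

\begin{lemma}[Gaussian conditioning \cite{Bolthausen}]\label{lem:cond}
Let $A$ be GOE and let $\Omega$ be independent of $A$. Let $e_1,e_2,\dots$ be orthonormal, with $e_k$ a function of $(\Omega,Ae_1,\dots,Ae_{k-1})$. Given these variables, $\sqrt n\,P_k^\perp Ae_k$ and $\ip{e_k,Ae_k}$ are independent, with laws $\mathcal N(0,P_k^\perp)$ and $\mathcal N(0,2/n)$.
\end{lemma}

\begin{proof}
Assume inductively that, given these variables, $P_{k-1}^\perp AP_{k-1}^\perp$ is distributed as the compression of a fresh GOE matrix. By orthogonal invariance, its blocks $\ip{e_k,Ae_k}$, $P_k^\perp Ae_k$ and $P_k^\perp AP_k^\perp$ are independent, with the laws of the corresponding GOE blocks. The vector $P_{k-1}Ae_k$ is already known, by symmetry of $A$. So revealing $Ae_k$ reveals exactly the first two blocks, and the induction continues.
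\end{proof}

\begin{lemma}[Bounded martingales]\label{lem:mart}
Let $(Y_k)$ be a martingale in $[-1,1]$ with increments $\Delta_k$, and let $(c_k)$ be predictable with $|c_k|\le2$. Given the past at time $j$, each of $\sum_{k>j}\Delta_k^2$ and $|\sum_{k>j}c_k\Delta_k|$ exceeds $8l$ with probability at most $4^{-l}$, for all integers $l\ge0$.
\end{lemma}

\begin{proof}
After any stopping time, the rest of the first sum has conditional mean at most $1$. The rest of the second has conditional second moment at most $4$. By the inequalities of Markov and Kolmogorov, either sum later moves by more than $4$ with conditional probability at most $1/4$. All jumps are at most $4$. Apply this at time $j$ and at the first times that the absolute value exceeds $8,16,\dots$.
\end{proof}

\begin{lemma}[Sums of vectors with subgaussian lengths]\label{lem:vector}
Let $v_1,\dots,v_n$ be independent centered random vectors in a Euclidean space, with $\Pr(|v_i|>t)\le Ce^{-ct^2}$. For every unit vector $e\in\R^n$ and every $q\ge1$, we have $\norm{\,|\sum_ie_iv_i|\,}_{L^q}\le C'\sqrt q$, where $C'$ depends only on $c$ and $C$.
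\end{lemma}

\begin{proof}
The inequality of Pinelis and Sakhanenko \cite{PS} states that, for $\lambda>0$,
\[
\E\cosh\Big(\lambda\Big|\sum_ie_iv_i\Big|\Big)\le\prod_i\E\big(\exp(\lambda|e_iv_i|)-\lambda|e_iv_i|\big).
\]
By the tail bound, the $i$th factor is at most $\exp(C''\lambda^2e_i^2)$. So $|\sum_ie_iv_i|$ is subgaussian.
\end{proof}

We also use the Burkholder--Davis--Gundy inequality for Brownian integrals, whose constant is $O(\sqrt q)$ \cite{Davis}. Suppose that $(x_k)$ and $(y_k)$ are adapted and that $y_{k+1}$ is $\mathcal N(0,\eta)$ given the past at time $k$. Then
\begin{equation}\label{eq:bdg}
\Big\|\sum_kx_ky_{k+1}\Big\|_{L^q}\le C\sqrt q\,\Big\|\Big(\eta\sum_kx_k^2\Big)^{1/2}\Big\|_{L^q}\le C\sqrt q\,\Big(\eta\sum_k\norm{x_k}_{L^q}^2\Big)^{1/2}\qquad(q\ge2).
\end{equation}

In the last lemma, $W_2$ is the quadratic Wasserstein distance and $\KL$ is relative entropy.

\begin{lemma}[Transport and entropy]\label{lem:transport}\leavevmode
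\begin{enumerate}
\item Let $\bar\nu$ be a standard Gaussian law conditioned on a convex set of positive measure. Then $W_2(\mu,\bar\nu)^2\le2\,\KL(\mu\,\|\,\bar\nu)$ for every probability measure $\mu$.
\item Let $\tilde\mu_j$ be the law of $\sqrt{1-\delta}\,J_j+\sqrt\delta\,Z$, where $J_j\sim\mu_j$ and $Z$ is an independent standard Gaussian vector. Then $\KL(\tilde\mu_1\,\|\,\tilde\mu_2)\le W_2(\mu_1,\mu_2)^2/(2\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Talagrand's inequality \cite{Talagrand} in its form for uniformly log-concave measures \cite{BL,OV}. For (2), couple $J_1$ and $J_2$ optimally. Given the pair, the two Gaussian laws have relative entropy $(1-\delta)|J_1-J_2|^2/(2\delta)$. Now use joint convexity of relative entropy.
\end{proof}

\end{document}
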